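\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nd}{\operatorname{nd}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sO}{\mathscr{O}}

\begin{document}
\title[Bogomolov--Sommese type vanishing in all bidegrees]
{Bogomolov--Sommese type vanishing theorems in all bidegrees on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For big line bundles, we find the exact range of bidegrees in which the Bogomolov--Sommese type vanishing theorem with multiplier ideal sheaves holds, in terms of the dimension of the singular locus of the metric. For nef line bundles, and for semi-positive metrics with analytic singularities, we prove a vanishing theorem in all bidegrees in terms of numerical dimensions along subvarieties. It contains the Kawamata--Viehweg vanishing theorem for nef line bundles on compact K\"ahler manifolds, which was expected by Demailly and Peternell.
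\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A singular Hermitian metric enters a vanishing theorem in two ways. Its curvature supplies the positivity, and its multiplier ideal sheaf accounts for the singularities. This is well understood for forms of type $(n,q)$ and $(p,n)$ on an $n$-dimensional manifold. In this article we treat the other bidegrees.

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$, and put $dd^c=\frac{i}{2\pi}\partial\dbar$. Let $h$ be a singular Hermitian metric on a holomorphic line bundle $L$, locally $h=e^{-\varphi}$ with $\varphi$ quasi-plurisubharmonic. Its curvature is $\Theta_h=dd^c\varphi$, and $\sI(h)=\sI(\varphi)$ is the sheaf of holomorphic germs $f$ with $|f|^2e^{-\varphi}$ locally integrable. We denote by $d(h)$ the largest dimension of an analytic subset at every point of which $h$ has positive Lelong number, with $\dim\emptyset=-1$. Thus $d(h)\leq n-1$.

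Suppose that $\Theta_h\geq\varepsilon\omega$ for some $\varepsilon>0$. The group $H^q(X,\Omega_X^p\otimes L\otimes\sI(h))$ vanishes for $p=n$, $q>0$ by the Demailly--Nadel theorem \cite{Nad90,Dem12}. Watanabe \cite[Theorem 1.1]{Wat23} proved that it vanishes for $q=n$, $p>0$, which is a form of the Bogomolov--Sommese theorem \cite{Bog78}. He also observed that Ramanujam's example \cite{Ram72} rules out the full range $p+q>n$. Watanabe's theorem was extended to pseudo-effective line bundles on compact K\"ahler manifolds by Li--Meng--Ning--Wang--Zhou \cite{LMNWZ25}. Versions with the numerical dimension of a class, in the line of \cite{Mou98,Bou02}, and with logarithmic poles are given in \cite{MQZ26b,LMPQZ26}. These extensions all concern the top degree $q=n$.

Our first result gives the whole range. Watanabe's theorem is its case $q=n$.

\begin{theorem}\label{big}
Assume that $\Theta_h\geq\varepsilon\omega$ in the sense of currents for some $\varepsilon>0$. Then
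\[
H^q(X,\Omega_X^p\otimes L\otimes\sI(h))=0\qquad\text{for } p+q>n \text{ and } q>d(h).
\]
Together with the Demailly--Nadel theorem, this is optimal. Namely, let $0\leq d<n$ and $0\leq p,q\leq n$, and suppose that either $p+q\leq n$, or $p<n$ and $q\leq d$. Then there is such a triple $(X,L,h)$ with $d(h)\leq d$ for which the group is not zero.
\end{theorem}

Next we drop strict positivity. For a nef class $\alpha$ and an irreducible subvariety $V$, put
\[
\nd(\alpha|_V)=\max\{k\mid \alpha^k\cdot[\omega]^{\dim V-k}\cdot V>0\}.
\]
A quasi-plurisubharmonic function, or a metric with such weights, has \emph{analytic singularities along $Z$} if it is smooth outside $Z$ and locally of the form $\sum_jc_j\log|\mathfrak a_j|^2+O(1)$. Here $c_j>0$, the $\mathfrak a_j$ are finitely many nonzero coherent ideals on $X$, $|\mathfrak a_j|^2$ is the sum of the squared moduli of local generators, and $Z$ is the union of their zero sets.

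For such a metric $h$, fix a log resolution $\mu:Y\to X$. By this we mean a composition of blow-ups with smooth centres over $Z$ such that $E=\mu^{-1}(Z)$ is a simple normal crossing divisor and the ideals $\mathfrak a_j$ become invertible. The singularities of $\mu^*h$ are then those of a real divisor $\Delta$ supported on $E$. We say that $(L,h)$ is \emph{nef} if the class $\alpha_h=\mu^*c_1(L)-[\Delta]$ is nef. This holds if $L$ is nef and $h$ is smooth. It also holds if $\Theta_h\geq0$, since $\alpha_h$ then contains a positive current with bounded potentials \cite{Dem92}. For $V\not\subset Z$, we write $\nd(L,h;V)$ for the numerical dimension of $\alpha_h$ on the strict transform of $V$.

\begin{theorem}\label{main}
Let $h$ have analytic singularities along $Z$, and let $(L,h)$ be nef. Assume that $q>\dim Z$ or $p=n$, and that
\[
p+q>2\dim V-\nd(L,h;V)
\]
for every irreducible subvariety $V\subset X$ with $\dim V\geq\max(p,q)$. Then
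\[
H^q(X,\Omega_X^p\otimes L\otimes\sI(h))=0.
\]
\end{theorem}

On the edges $p=n$ and $q=n$, the only subvariety to be tested is $X$ itself. Taking $h$ smooth, we obtain the following.

\begin{corollary}\label{nef}
Let $L$ be a nef line bundle on $X$. Then $H^q(X,\Omega_X^p\otimes L)=0$ if $p+q>2\dim V-\nd(L|_V)$ for every irreducible $V$ with $\dim V\geq\max(p,q)$. In particular:
\begin{itemize}
\item[(1)] $H^q(X,K_X\otimes L)=0$ for $q>n-\nd(L)$.
\item[(2)] If $\nd(L|_V)\geq2\dim V-n$ for all $V$, then $H^q(X,\Omega_X^p\otimes L)=0$ for $p+q>n$.
\end{itemize}
\end{corollary}

The bound is sharp (Remark \ref{sharp}). For semi-ample line bundles on projective manifolds, bounds of this kind in terms of the fibres of the associated morphism are due to Esnault--Viehweg \cite{EV89}; see also \cite{dCM02}. For nef line bundles on projective manifolds, Wu \cite{Wu20} obtained the range $p+q>n+\max(\dim\mathbb B_+(L),0)$, where $\mathbb B_+(L)$ is the augmented base locus. The corollary gives the larger range $p+q>n$, $\max(p,q)>\dim\mathbb B_+(L)$.

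Statement (1) is the Kawamata--Viehweg theorem when $X$ is projective. In the K\"ahler case it was expected by Demailly and Peternell \cite{DP03}, who proved it for $q\geq n-1$, and to our knowledge it was open in general. The theorem of Cao and Guan--Zhou \cite{Cao14,GZ15} involves the multiplier ideal and the numerical dimension of a positive current in $c_1(L)$, and the latter can be smaller than $\nd(L)$. We prove (1) also with arbitrary singularities. For projective $X$ the following statement is due to Meng--Qing--Zhou \cite{MQZ26a}.

\begin{theorem}\label{KV}
Let $\theta$ be a smooth closed $(1,1)$-form on $X$ whose class $\alpha$ is nef, and let $h$ be a singular Hermitian metric on $L$ with $\Theta_h\geq\theta$. Then
\[
H^q(X,K_X\otimes L\otimes\sI(h))=0\qquad\text{for } q>n-\nd(\alpha).
\]
\end{theorem}

The proofs start from the following observation. If the curvature is a difference $\chi-\beta$ of K\"ahler forms, then the curvature operator on $(p,q)$-forms, computed with respect to $\chi$, is at least $p+q-n-\tr_\chi\beta$. The trace $\tr_\chi\beta$ is the quantity which appears in the $J$-equation. For a nef class $\alpha$, it can be made smaller than $n-\nd(\alpha)+1$ outside an analytic set, at the cost of arbitrarily small singularities. This rests on a result of Liu \cite{Liu26}, of which we include a direct proof. We then deal with the analytic set by induction over the centres of a resolution.

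For $p,q<n$, we do not know whether Theorem \ref{main} extends to semi-positive metrics with arbitrary singularities. We do not treat the vector bundle statements of \cite{Wat23}.

\section{Proof of Theorem \ref{big}}

We begin with a logarithmic vanishing theorem, which will also be used in the later sections.

A \emph{pair} $(Y,E)$ consists of a connected compact K\"ahler manifold $Y$ of dimension $m$ and a reduced simple normal crossing divisor $E=\sum E_i$, possibly empty. We fix smooth metrics on the bundles $\sO(E_i)$ for which the canonical sections satisfy $|s_i|^2<e^{-1}$. For a line bundle $L$ on $Y$ and a real divisor $\Delta=\sum a_iE_i$, put
\begin{align*}
\sF^p=\sF^p(Y,E,\Delta)&=\Omega^p_Y(\log E)\otimes L(-\lfloor\Delta\rfloor-E),\\
\sG^p=\sG^p(Y,E,\Delta)&=\Omega^{m-p}_Y(\log E)\otimes L^{-1}(\lfloor\Delta\rfloor).
\end{align*}
Pull-backs of $L$ will again be denoted by $L$. The wedge product $\sF^p\otimes\sG^p\to K_Y$ is a perfect pairing. By Serre duality, a smooth $\dbar$-closed $\sF^p$-valued $(0,q)$-form $f$ is therefore exact if and only if
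\begin{equation}\label{serre}
\int_Yf\wedge g=0\quad\text{for all smooth $\dbar$-closed $\sG^p$-valued $(0,m-q)$-forms $g$.}
\end{equation}

We call a smooth closed semi-positive $(1,1)$-form $\beta$ \emph{K\"ahler modulo $E$} if $[\beta]-\sum e_i[E_i]$ is a K\"ahler class for some $e_i\geq0$. The pull-back of a K\"ahler form by a composition of blow-ups with smooth centres has this property, provided that the exceptional divisors lie in $E$.

The next theorem is a variant of the logarithmic Akizuki--Nakano theorems of \cite{EV92,HLWY23}; see also \cite{Wat26} for big line bundles.

\begin{theorem}\label{L2}
Let $h$ be a smooth metric on $L|_{Y\setminus E}$ whose local weights on $Y$ are $\sum a_i\log|s_i|^2+O(1)$, and let $\beta$ be K\"ahler modulo $E$. Assume that, for some constant $c>0$,
\[
\chi:=\Theta_h+\beta>0\quad\text{and}\quad\tr_\chi\beta\leq c<p+q-m\qquad\text{on }Y\setminus E.
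\]
Then $H^q(Y,\sF^p(Y,E,\Delta))=0$.
\end{theorem}

\begin{proof}
Since the K\"ahler cone is open, we may assume that all $e_i>0$. Choose $v\in C^\infty(Y)$ such that $\beta+dd^c(v+\sum e_i\log|s_i|^2)$ is the restriction to $Y\setminus E$ of a K\"ahler form on $Y$. Put
\[
\rho=v+\sum e_i\log|s_i|^2-\kappa\sum\log(-\log|s_i|^2).
\]
For small $\kappa>0$, the form $\omega_P=\beta+dd^c\rho$ is a complete K\"ahler metric of Poincar\'e type on $Y\setminus E$. Let $h_\eta=he^{-\eta\rho}$. As $\beta\leq c\chi$, we have
\[
\chi_\eta:=\Theta_{h_\eta}+\beta=\chi-\eta\beta+\eta\omega_P\geq(1-c\eta)\chi+\eta\omega_P.
\]
Fix $0<\eta<1/c$ so small that $c':=c/(1-c\eta)<p+q-m$ and $a_i+\eta e_i<\lfloor a_i\rfloor+1$ for all $i$. Then $\chi_\eta$ is a complete K\"ahler metric with $\tr_{\chi_\eta}\beta\leq c'$.

Let $b_1,\dots,b_m\geq0$ be the eigenvalues of $\beta$ with respect to $\chi_\eta$. Those of $\Theta_{h_\eta}$ are $1-b_j$. Hence the eigenvalues of $[\Theta_{h_\eta},\Lambda_{\chi_\eta}]$ on $(p,q)$-forms are
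\[
p+q-m-\Bigl(\sum_{j\in J}b_j+\sum_{j\in K}b_j-\sum_{j=1}^mb_j\Bigr)\geq p+q-m-c'>0,\qquad|J|=p,\ |K|=q.
\]
By \cite[Chapter VIII, Theorem 4.5]{Dem}, every $\dbar$-closed $L$-valued $(p,q)$-form in $L^2(Y\setminus E,\chi_\eta,h_\eta)$ is $\dbar u$ for some $u\in L^2$.

The volume of $\chi_\eta$ is finite. Indeed, $\chi_\eta\leq\omega_Y+dd^cw$ for some K\"ahler form $\omega_Y$ on $Y$ and some $w\in C^\infty(Y\setminus E)$ which is bounded above. The function $w$ extends to an $\omega_Y$-plurisubharmonic function, and the Monge--Amp\`ere measure of $\max(w,-j)$ has mass $\int_Y\omega_Y^m$ for every $j$. Letting $j\to\infty$ gives the claim.

Now let $f$ and $g$ be as in \eqref{serre}. On $Y\setminus E$ we regard them as forms of types $(p,q)$ and $(m-p,m-q)$ with values in $L$ and $L^{-1}$. Since $\chi_\eta\geq\eta\omega_P$, the norms of logarithmic forms grow at most like powers of $-\log|s_i|$. So for some $C$ and $N$,
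\begin{align*}
|f|^2_{\chi_\eta,h_\eta}&\leq C\prod|s_i|^{2(\lfloor a_i\rfloor+1-a_i-\eta e_i)}\bigl|\log|s_i|\bigr|^N,\\
|g|^2_{\chi_\eta,h_\eta^{-1}}&\leq C\prod|s_i|^{2(a_i+\eta e_i-\lfloor a_i\rfloor)}\bigl|\log|s_i|\bigr|^N.
\end{align*}
All exponents of the $|s_i|$ are positive. Thus $f$ and $g$ are bounded, and hence square integrable. Write $f=\dbar u$ with $u\in L^2$. By completeness, there are compactly supported functions $0\leq\vartheta_j\leq1$ on $Y\setminus E$ with $\vartheta_j\to1$ and $\sup|d\vartheta_j|_{\chi_\eta}\to0$. Then
\[
\int_Yf\wedge g=\lim_j\int\vartheta_j\,\dbar u\wedge g=-\lim_j\int\dbar\vartheta_j\wedge u\wedge g=0,
\]
which is \eqref{serre}.
\end{proof}

The following lemma brings the vanishing down from a log resolution. This is where the dimension of the singular locus enters.

\begin{lemma}\label{transfer}
Let $h$ be a metric on $L\to X$ with analytic singularities along $Z$, and let $\mu:Y\to X$, $E$, $\Delta$ be as in the introduction. Assume that $H^q(Y,\sF^p(Y,E,\Delta))=0$. If $q>\dim Z$ or $p=n$, then $H^q(X,\Omega_X^p\otimes L\otimes\sI(h))=0$.
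\end{lemma}

\begin{proof}
We use the standard facts
\[
\mu_*K_Y(-\lfloor\Delta\rfloor)=K_X\otimes\sI(h),\qquad R^i\mu_*K_Y(-\lfloor\Delta\rfloor)=0\quad(i>0).
\]
The second follows from Nadel's theorem on weakly pseudoconvex K\"ahler manifolds \cite[Chapter 5]{Dem12}. One applies it over a coordinate ball of $X$ to the weight $\mu^*(\varphi+A|z|^2)+\eta(v+\sum e_i\log|s_i|^2)$, with $A$ large, $\eta$ small, and $v,e_i$ chosen for $\beta=\mu^*\omega$ as in the preceding proof. Put
\[
\mathscr S=\Omega_X^p\otimes L\otimes\sI(h),\qquad\mathscr H=\mu^*(\Lambda^{n-p}T_X\otimes L)\otimes K_Y(-\lfloor\Delta\rfloor).
\]
By the projection formula, $\mu_*\mathscr H=\mathscr S$ and $H^q(Y,\mathscr H)=H^q(X,\mathscr S)$. If $p=n$, then $\mathscr H=\sF^n$ and we are done.

In general, $\sF^p=\Lambda^{n-p}T_Y(-\log E)\otimes K_Y\otimes L(-\lfloor\Delta\rfloor)$, so the differential of $\mu$ gives a morphism $\sF^p\to\mathscr H$. Let $\mathscr S'=\Omega_X^p\otimes L\otimes\sI_Z^N$, where $\sI_Z$ is the ideal of $Z$. For large $N$, the pull-back of forms gives a morphism $\mathscr S'\to\mu_*\sF^p$. The composite $\mathscr S'\to\mathscr S$ is the identity outside $Z$. It is therefore injective, with coherent cokernel supported on $Z$. As $q>\dim Z$, the map $H^q(X,\mathscr S')\to H^q(X,\mathscr S)$ is surjective. But this map factors through $H^q(Y,\sF^p)=0$.
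\end{proof}

We also need Demailly's approximation, in the following form.

\begin{lemma}\label{approx}
Let $h=h_0e^{-\varphi}$ with $h_0$ smooth, and assume that $\Theta_h\geq\theta$ for a smooth form $\theta$. Then there are metrics $h_k=h_0e^{-\varphi_k}$ with analytic singularities along sets $Z_k$, and numbers $\varepsilon_k\to0$, such that
\[
\Theta_{h_k}\geq\theta-\varepsilon_k\omega,\qquad\varphi_k\geq\tfrac{k}{k-1}\varphi-O(1),\qquad\sI(h_k)\subset\sI(h),\qquad\dim Z_k\leq d(h).
\]
\end{lemma}

\begin{proof}
By \cite{Dem92} and \cite[\S1]{Dem15}, there are functions $\tilde\varphi_k=\frac1k\log|\sI(k\varphi)|^2+O(1)$, smooth outside the zero set $Z_k$ of $\sI(k\varphi)$, such that $\tilde\varphi_k\geq\varphi-O(1)$ and $\Theta_{h_0}+dd^c\tilde\varphi_k\geq\theta-o(1)\omega$. Put $\varphi_k=\frac k{k-1}\tilde\varphi_k$. The first two assertions are clear. The function $e^{k(\tilde\varphi_k-\varphi)}$ is locally integrable, and
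\[
e^{-\varphi}=\bigl(e^{k(\tilde\varphi_k-\varphi)}\bigr)^{1/k}\bigl(e^{-\varphi_k}\bigr)^{(k-1)/k},
\]
so H\"older's inequality gives the third. By Skoda's lemma, $\varphi$ has positive Lelong number at every point of $Z_k$, which gives the last.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
Take $h_k$ as in Lemma \ref{approx} with $\Theta_{h_k}\geq\frac\varepsilon2\omega$, and let $\mu:Y\to X$ be a log resolution of $h_k$. For $\beta=\delta\mu^*\omega$ and $\chi=\mu^*\Theta_{h_k}+\beta$, we have $\tr_\chi\beta\leq2n\delta/\varepsilon$ on $Y\setminus E$. This is less than $1\leq p+q-n$ for small $\delta>0$. Since $q>\dim Z_k$, Theorem \ref{L2} and Lemma \ref{transfer} give
\[
H^q(X,\Omega_X^p\otimes L\otimes\sI(h_k))=0.
\]
The quotient $\sI(h)/\sI(h_k)$ is supported on $Z_k$, so this group surjects onto $H^q(X,\Omega_X^p\otimes L\otimes\sI(h))$. This proves the vanishing. The optimality is shown by the following examples.
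\end{proof}

\noindent\textbf{Counterexamples.}
Suppose first that $p+q\leq n$. Let $C$ be a curve of genus at least $2$. The group $H^j(C,\Omega_C^i\otimes K_C)$ is nonzero for $(i,j)=(0,0),(1,0),(0,1)$. By the K\"unneth formula, $H^q(X,\Omega_X^p\otimes L)\neq0$ for $X=C^n$ and the ample line bundle $L=K_X$.

It remains to treat $p<n$ and $1\leq q\leq d$. Let $B$ be an abelian variety of dimension $q$ with an ample line bundle $A$, and put $r=n-q\geq1$. Let $\pi:X=\mathbb P(\sO_B\oplus A^{\oplus r})\to B$ be the bundle of rank one quotients, and let $\xi=\sO_X(1)$. The tautological sections $z_1,\dots,z_r$ of $\xi\otimes\pi^*A^{-1}$ cut out a section $Z\cong B$ of $\pi$, and
\[
\xi|_Z=\sO_B,\qquad\Omega^1_X|_Z=\Omega^1_B\oplus A^{\oplus r}.
\]
Put $l=\min(p,r-1)$, so that $0\leq p-l\leq q$, and let $L=\xi^M\otimes\pi^*A^{-l}$ with $M>l$. In additive notation,
\[
L=(l+\tfrac12)(\xi-\pi^*A)+\bigl((M-l-\tfrac12)\xi+\tfrac12\pi^*A\bigr).
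\]
The second summand is ample, because $\xi$ is nef and $\pi$-ample. Hence $L$ has a metric $h$ with $\Theta_h\geq\varepsilon\omega$ whose weights are $(l+\frac12)\log\sum|z_j|^2$ up to smooth functions. We have $d(h)=q$, and $\sI(h)=\sO_X$ since $l+\frac12<r$.

The bundle $(\Omega_X^p\otimes L)|_Z$ has the nonzero trivial direct summand $\Omega_B^{p-l}\otimes\Lambda^l(A^{\oplus r})\otimes A^{-l}$, so its $H^q$ is not zero. For large $M$, relative Serre vanishing for $\pi$ and $\dim B=q$ give $H^{q+1}(X,\Omega_X^p\otimes L\otimes\sI_Z)=0$. Therefore $H^q(X,\Omega_X^p\otimes L\otimes\sI(h))\neq0$.

\section{Nef classes and K\"ahler currents with bounded trace}

In this section $Y$ is a connected compact K\"ahler manifold of dimension $m\geq1$. Our aim is the following theorem, which produces the metrics needed in Theorem \ref{L2}.

\begin{theorem}\label{small}
Let $\theta$ be a smooth closed $(1,1)$-form whose class $\alpha$ is nef, and let $c>m-\nd(\alpha)$. Then there is a function $\psi$ with analytic singularities along a proper analytic subset $Z$ with the following property. For every $t\in(0,1)$ there are $u_t\in C^\infty(Y)$ and a K\"ahler form $\beta_t$ such that
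\[
\chi_t:=\theta+dd^c(t\psi+u_t)+\beta_t>0\quad\text{and}\quad\tr_{\chi_t}\beta_t\leq c\qquad\text{on }Y\setminus Z.
\]
\end{theorem}

We deduce it from a statement about K\"ahler classes.

\begin{proposition}[{Liu \cite[Theorems 1.1 and 1.3]{Liu26}}]\label{J}
Let $\theta$ be a smooth closed form in a K\"ahler class $\gamma$, let $\beta$ be a K\"ahler form, and let
\[
c>c_0:=m\,\frac{\gamma^{m-1}\cdot[\beta]}{\gamma^m}.
\]
Then there is a function $\psi=\frac1k\log|\mathfrak a|^2+O(1)$ with analytic singularities along a proper analytic subset $Z$ such that $\chi=\theta+dd^c\psi>0$ and $\tr_\chi\beta\leq c$ on $Y\setminus Z$.
\end{proposition}

Since \cite{Liu26} is a recent preprint which proves much more, we give a complete proof of this statement. Like Liu's, it combines a duality argument, Yau's theorem and Demailly's Bergman kernel approximation. We use repeatedly that $\chi\mapsto\tr_\chi\beta$ is convex and decreasing on positive definite forms, and that $\tr_\chi\beta\leq c$ implies $\beta\leq c\chi$. We denote by $\varrho_r$ a standard radial mollifier.

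\begin{lemma}\label{current}
For every $c_1>c_0$ there is a closed positive current $T=\theta+dd^c\varphi$ such that, in every chart on which $dd^c|z|^2\leq\beta$, the forms $T*\varrho_r$ are positive definite and satisfy $\tr_{T*\varrho_r}dd^c|z|^2\leq c_1$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a smooth positive volume form of mass one. By Yau's theorem \cite{Yau78}, there is a K\"ahler form $\chi\in\gamma$ with $\chi^m=(\gamma^m)\,\sigma$. For this form,
\begin{equation}\label{yau}
\int_Y(\tr_\chi\beta)\,\sigma=\frac m{\gamma^m}\int_Y\beta\wedge\chi^{m-1}=c_0.
\end{equation}
Choose a uniformly dense sequence $\sigma_1,\sigma_2,\dots$ of such volume forms. For each $N$, consider the convex set
\[
S=\Bigl\{x\in\mathbb R^N\Bigm|\text{some K\"ahler form $\chi\in\gamma$ has }\int_Y(\tr_\chi\beta)\,\sigma_i\leq x_i\text{ for all }i\leq N\Bigr\}.
\]
It meets the open set $\{x\mid x_i<c_1\text{ for all }i\}$. Otherwise, separation of convex sets would give $\lambda_i\geq0$ with $\sum\lambda_i=1$ and $\sum\lambda_ix_i\geq c_1$ on $S$, contradicting \eqref{yau} for $\sigma=\sum\lambda_i\sigma_i$. So there are K\"ahler forms $\chi_N\in\gamma$ with $\int(\tr_{\chi_N}\beta)\,\sigma_i<c_1$ for $i\leq N$.

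Given $\delta>0$, any continuous nonnegative volume form $\sigma$ of mass one is at most $(1+\delta)\sigma_i$ for some $i$. Hence
\begin{equation}\label{limsup}
\limsup_{N\to\infty}\int_Y(\tr_{\chi_N}\beta)\,\sigma\leq c_1.
\end{equation}
After passing to a subsequence, $\chi_N$ converges weakly to a closed positive current $T\in\gamma$. In a chart as in the statement, Jensen's inequality gives
\[
\tr_{\chi_N*\varrho_r}dd^c|z|^2\leq(\tr_{\chi_N}\beta)*\varrho_r.
\]
At each point, the upper limit of the right-hand side is at most $c_1$ by \eqref{limsup}, and $\chi_N*\varrho_r$ converges to $T*\varrho_r$. The lemma follows.
\end{proof}

\begin{lemma}\label{bergman}
Let $u$ be plurisubharmonic near the closure of a ball $B\subset\mathbb C^m$. Assume that, for all small $r$, the complex Hessian $H_r$ of $u_r=u*\varrho_r$ is positive definite with $\tr H_r^{-1}\leq b$ on $\overline B$. Let
\[
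K(x)=\sup\Bigl\{|f(x)|^2\Bigm|f\in\sO(B),\ \|f\|^2:=\int_B|f|^2e^{-u}\leq1\Bigr\}.
\]
Then, on $\{K>0\}$, the complex Hessian $H$ of $\log K$ is positive definite and $\tr H^{-1}\leq b$.
\end{lemma}

\begin{proof}
Translate so that the point under consideration is $0$. Choose an orthonormal basis $f_0,f_1,\dots$ of the Bergman space with $f_l(0)=0$ for $l\geq1$. Then $K=\sum|f_l|^2$, and at $0$ we have
\[
H(\zeta)=|f_0(0)|^{-2}\sum_{l\geq1}|\partial_\zeta f_l(0)|^2.
\]
For a linear form $\ell$, the function $\ell f_0$ is square integrable and vanishes at $0$. Expanding it in $f_1,f_2,\dots$ and using the Cauchy--Schwarz inequality, we get $|\ell(\zeta)|^2\leq\|\ell f_0\|^2H(\zeta)$. So $H$ is positive definite, and
\[
\tr H^{-1}\leq\sum_j\|z_jf_0\|^2=\sum_j\|\bar z_jf_0\|^2.
\]
For every $g$ in the Bergman space, $\langle g,\bar z_jf_0\rangle=\langle z_jg,f_0\rangle=0$, because $z_jg$ vanishes at $0$. Thus $\bar z_jf_0$ is the solution of $\dbar v=f_0\,d\bar z_j$ of minimal norm. H\"ormander's estimate for the weight $u_r\geq u$ gives solutions $v_{j,r}$ of these equations with
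\[
\sum_j\int_B|v_{j,r}|^2e^{-u_r}\leq\int_B(\tr H_r^{-1})|f_0|^2e^{-u_r}\leq b.
\]
Since $u_r$ decreases to $u$, weak limits as $r\to0$ are solutions $v_j$ with $\sum\|v_j\|^2\leq b$. By minimality, $\sum\|\bar z_jf_0\|^2\leq b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{J}]
Fix $c_1>c_0$ and $\delta\in(0,1)$ with $(1+\delta)c_1\leq(1-\delta)c$, and take $\varphi$ from Lemma \ref{current}. Choose finitely many coordinate balls $B_a''\Subset B_a'\Subset B_a$ such that the $B_a''$ cover $Y$ and, near $\overline{B_a}$,
\[
dd^c|z|^2\leq\beta\leq(1+\delta)\,dd^c|z|^2,\qquad\theta=dd^c\phi_a\quad\text{with $\phi_a$ smooth}.
\]
Let $K_a$ be the function of Lemma \ref{bergman} for the weight $k(\phi_a+\varphi)$ on $B_a$, and put $w_a=\frac1k\log K_a-\phi_a$. As is well known \cite{Dem92,Dem12}, the Bergman space generates the ideal $\mathfrak a=\sI(k\varphi)$ on $B_a$, and locally $w_a=\frac1k\log|\mathfrak a|^2+O(1)$. Let $Z$ be the zero set of $\mathfrak a$. Lemma \ref{bergman} with $b=c_1/k$ shows that, on $B_a\setminus Z$,
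\begin{equation}\label{local}
\chi_a:=\theta+dd^cw_a>0,\qquad\tr_{\chi_a}\beta\leq(1+\delta)c_1.
\end{equation}

We claim that there is a constant $C$, independent of $k$, such that
\begin{equation}\label{compare}
w_a\leq w_b+C/k\qquad\text{on }\overline{B_a'}\cap\overline{B_b'}.
\end{equation}
A point $x$ of this set is the centre of a ball $D\subset B_a\cap B_b$ of fixed radius, in the coordinates of $B_b$. On $D$, write $\phi_b-\phi_a=2\operatorname{Re}g$ with $g$ holomorphic. Let $\vartheta$ be a cut-off function on $D$ which equals $1$ on the ball of half the radius. Given $f$ of norm one in the Bergman space of $B_a$, solve $\dbar v=fe^{kg}\,\dbar\vartheta$ on $B_b$ by H\"ormander's estimate with the weight
\[
k(\phi_b+\varphi)+m\log|z-x|^2+|z|^2.
\]
Then $v(x)=0$. Since $|fe^{kg}|^2e^{-k\phi_b}=|f|^2e^{-k\phi_a}$, the holomorphic function $\vartheta fe^{kg}-v$ has norm bounded independently of $k$, $x$ and $f$ in the Bergman space of $B_b$. Evaluating it at $x$ gives \eqref{compare}.

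Choose smooth functions $\tau_a$ on $B_a$ with $\tau_a=0$ on $B_a''$ and $\tau_a=-1$ near $\partial B_a'$. Fix $\eta>0$ such that $\eta\,dd^c\tau_a\geq-(\delta/c)\beta$ on $\overline{B_a'}$ for all $a$, and then fix $k$ with $C/k<\eta/4$. For $x\notin Z$, let $\psi(x)$ be the regularized maximum \cite[Chapter I, Lemma 5.18]{Dem}, with parameter $\eta/4$, of the numbers $(w_a+\eta\tau_a)(x)$ with $x\in B_a'$. By \eqref{compare}, the term of index $a$ does not contribute near $\partial B_a'$. So $\psi$ is smooth on $Y\setminus Z$, and $\psi=\frac1k\log|\mathfrak a|^2+O(1)$.

At each point, $\theta+dd^c\psi$ is at least a convex combination of the forms $\chi_a+\eta\,dd^c\tau_a$. By \eqref{local} we have $\beta\leq c\chi_a$, so these forms are at least $(1-\delta)\chi_a$. Convexity now gives $\tr_{\theta+dd^c\psi}\beta\leq(1+\delta)c_1/(1-\delta)\leq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
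Let $\nu=\nd(\alpha)$, and fix $c'$ with $m-\nu<c'<c$. For a K\"ahler form $\omega$ on $Y$, the polynomial $P(\varepsilon)=(\alpha+\varepsilon[\omega])^m$ vanishes to order exactly $m-\nu$ at $0$. Hence
\[
m\,\frac{(\alpha+\varepsilon[\omega])^{m-1}\cdot\varepsilon[\omega]}{(\alpha+\varepsilon[\omega])^m}=\frac{\varepsilon P'(\varepsilon)}{P(\varepsilon)}\longrightarrow m-\nu\qquad(\varepsilon\to0).
\]
Fix $\varepsilon>0$ for which this quotient is less than $c'$, and put $\beta=\varepsilon\omega$. Proposition \ref{J}, applied to the K\"ahler class $\alpha+[\beta]$, gives $\psi$ and $Z$ such that $\chi=\theta+\beta+dd^c\psi>0$ and $\tr_\chi\beta\leq c'$ on $Y\setminus Z$.

Let $\tau=c/c'-1>0$ and $t\in(0,1)$. As $\alpha$ is nef, there is a smooth function $u_t$ with $(1-t)\theta+dd^cu_t+\tau t\beta\geq0$. Put $\beta_t=(1+\tau)t\beta$. Then
\[
\chi_t=t\chi+\bigl((1-t)\theta+dd^cu_t+\tau t\beta\bigr)\geq t\chi,
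\]
and therefore $\tr_{\chi_t}\beta_t\leq(1+\tau)c'=c$.
\end{proof}

\section{Blow-ups and logarithmic vanishing for nef classes}

In this section we prove the logarithmic form of Theorem \ref{main}.

\begin{theorem}\label{log}
Let $(Y,E)$ be a pair, $L$ a line bundle on $Y$, and $\Delta$ a real divisor supported on $E$ such that $\alpha=c_1(L)-[\Delta]$ is nef. Assume that
\begin{equation}\label{hyp}
p+q>2\dim V-\nd(\alpha|_V)
\end{equation}
for every irreducible subvariety $V\not\subset E$ with $\dim V\geq\max(p,q)$. Then
\[
H^q\bigl(Y,\Omega_Y^p(\log E)\otimes L(-\lfloor\Delta\rfloor-E)\bigr)=0.
\]
\end{theorem}

We first examine a single blow-up. Let $C\subsetneq Y$ be a connected submanifold having normal crossings with $E$. Let $\pi:Y'\to Y$ be the blow-up along $C$, which is the identity if $C$ is a divisor. Put
\[
F=\pi^{-1}(C),\qquad E'=\pi^{-1}(E),\qquad E''=E'\cup F,\qquad\Delta'=\pi^*\Delta.
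\]
If $C\not\subset E$, then $C$ is transversal to all strata of $E$. In that case $(C,E|_C)$ is a pair and $\lfloor\Delta|_C\rfloor=\lfloor\Delta\rfloor|_C$.

\begin{lemma}\label{blowup}
Assume that $H^q(Y',\sF^p(Y',E'',\Delta'))=0$. If $C\not\subset E$, assume also that $H^q(C,\sF^p(C,E|_C,\Delta|_C))=0$. Then $H^q(Y,\sF^p(Y,E,\Delta))=0$.
\end{lemma}

\begin{proof}
Write $\sF=\sF^p(Y,E,\Delta)$ and $\sF'=\sF^p(Y',E',\Delta')$, and define $\sG$ and $\sG'$ in the same way. Consider a component of $E'$, and let $m_i\geq0$ be its multiplicity in $\pi^*E_i$. The $m_i$ are not all zero, so
\[
\sum m_i\lfloor a_i\rfloor\leq\Bigl\lfloor\sum m_ia_i\Bigr\rfloor,\qquad\sum m_i(\lfloor a_i\rfloor+1)\geq\Bigl\lfloor\sum m_ia_i\Bigr\rfloor+1.
\]
Logarithmic forms pull back to logarithmic forms. Hence $\pi^*$ maps $\sG$ to $\sG'$ and $\sF$ to $\sF'$. It preserves the integrals in \eqref{serre}, so
\[
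\pi^*:H^q(Y,\sF)\longrightarrow H^q(Y',\sF')
\]
is injective. If $C\subset E$, then $E''=E'$ and we are done.

Suppose that $C\not\subset E$. The restriction of forms $\sF\to\sF^p(C,E|_C,\Delta|_C)$ is surjective; let $\mathscr K$ be its kernel. By assumption, $H^q(Y,\mathscr K)\to H^q(Y,\sF)$ is surjective. On $Y'$, the kernel of the restriction of forms $\sF'\to\sF^p(F,E'|_F,\Delta'|_F)$ is $\sF^p(Y',E'',\Delta')$, by \cite[2.3(c)]{EV92}. A form whose restriction to $C$ is zero pulls back to a form whose restriction to $F$ is zero. So the composite
\[
H^q(Y,\mathscr K)\longrightarrow H^q(Y,\sF)\longrightarrow H^q(Y',\sF')
\]
factors through $H^q(Y',\sF^p(Y',E'',\Delta'))=0$. Its first arrow is surjective and its second is injective, so $H^q(Y,\sF)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
We fix $p,q$ and use induction on $m=\dim Y$. If $m<\max(p,q)$, the group is trivially zero. Otherwise \eqref{hyp} applies to $V=Y$, and we can choose $c$ with
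\[
m-\nd(\alpha)<c<p+q-m.
\]
Fix a smooth metric $h_0$ on $L$. The curvature of $h_0\prod|s_i|^{-2a_i}$ on $Y\setminus E$ is the restriction of a smooth form $\theta\in\alpha$. Apply Theorem \ref{small} to $\theta$ and $c$. We obtain $\psi=\frac1k\log|\mathfrak a|^2+O(1)$, together with $u_t$ and $\beta_t$ for every $t\in(0,1)$.

By Hironaka's principalization theorem, in the form of a resolution of the marked ideal $(Y,\mathfrak a,E,1)$ (see \cite{Wlo09}), there is a sequence of pairs
\[
(Y_N,E^{(N)})\longrightarrow\cdots\longrightarrow(Y_0,E^{(0)})=(Y,E)
\]
with the following properties. The map $Y_{j+1}\to Y_j$ is the blow-up along a connected submanifold $C_j\subsetneq Y_j$ having normal crossings with $E^{(j)}$. The divisor $E^{(j+1)}$ is the preimage of $E^{(j)}\cup C_j$. Finally, $\mathfrak a$ pulls back to the ideal of a divisor supported on $E^{(N)}$. Let $\Delta_j$ be the pull-back of $\Delta$ to $Y_j$.

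We first prove the vanishing on $Y_N$. The pull-back of $\psi$ has the singularities of an effective real divisor $\Gamma$ supported on $E^{(N)}$. Choose $t>0$ so small that $\lfloor\Delta_N+t\Gamma\rfloor=\lfloor\Delta_N\rfloor$. The pull-back of the metric
\[
h_0\,e^{-t\psi-u_t}\prod|s_i|^{-2a_i}
\]
has the singularities of $\Delta_N+t\Gamma$, and the pull-back of $\beta_t$ is K\"ahler modulo $E^{(N)}$. By Theorem \ref{small}, they satisfy the assumptions of Theorem \ref{L2}. Hence
\begin{equation}\label{top}
H^q\bigl(Y_N,\sF^p(Y_N,E^{(N)},\Delta_N)\bigr)=0.
\end{equation}

Next, consider a centre $C_j\not\subset E^{(j)}$, and let $\alpha_j$ be the pull-back of $\alpha$ to $C_j$. This class is nef. The map $Y_j\setminus E^{(j)}\to Y\setminus E$ is an open embedding. So an irreducible subvariety $W\subset C_j$ with $W\not\subset E^{(j)}$ maps bimeromorphically onto a subvariety $V\not\subset E$ of $Y$. A K\"ahler form on $Y_j$ dominates a positive multiple of the pull-back of a K\"ahler form on $Y$, whence $\nd(\alpha_j|_W)\geq\nd(\alpha|_V)$. Thus the pair $(C_j,E^{(j)}|_{C_j})$ and the divisor $\Delta_j|_{C_j}$ satisfy \eqref{hyp}. As $\dim C_j<m$, the induction hypothesis gives
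\[
H^q\bigl(C_j,\sF^p(C_j,E^{(j)}|_{C_j},\Delta_j|_{C_j})\bigr)=0.
\]
Starting from \eqref{top} and applying Lemma \ref{blowup} for $j=N-1,\dots,0$, we obtain the theorem.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{KV}}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{nef}]
Let $\mu:Y\to X$ be the log resolution of $h$. The irreducible subvarieties of $Y$ not contained in $E$ are the strict transforms of the irreducible subvarieties of $X$ not contained in $Z$. So $\alpha_h$ satisfies \eqref{hyp}, and Theorem \ref{log} gives $H^q(Y,\sF^p(Y,E,\Delta))=0$. Lemma \ref{transfer} completes the proof of the theorem. The corollary is the case in which $h$ is smooth and $Z$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KV}]
Write $h=h_0e^{-\varphi}$ with $h_0$ smooth and $\varphi\leq0$. Choose $c$ with $n-\nd(\alpha)<c<q$, and apply Theorem \ref{small} to $\theta$ and $c$. By the strong openness theorem \cite{GZ15} and the compactness of $X$, we can fix $t\in(0,1)$ such that
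\[
\sI\bigl((1+t)\varphi+t\psi\bigr)=\sI(\varphi).
\]
Let $h_k=h_0e^{-\varphi_k}$ be as in Lemma \ref{approx}, and put
\[
h'=h_ke^{-t\psi-u_t},\qquad\beta=\beta_t+\varepsilon_k\omega.
\]
The metric $h'$ has analytic singularities. If $k/(k-1)\leq1+t$, then
\[
\sI(h)=\sI\bigl((1+t)\varphi+t\psi\bigr)\subset\sI(h')\subset\sI(h_k)\subset\sI(h),
\]
so $\sI(h')=\sI(h)$. Outside the singular set of $h'$, we have $\chi:=\Theta_{h'}+\beta\geq\chi_t$. Moreover $\beta\leq(1+o(1))\beta_t$ as $k\to\infty$. For large $k$, the trace $\tr_\chi\beta$ is therefore bounded by a constant less than $q$. Theorem \ref{L2} with $p=n$, applied on a log resolution of $h'$, and Lemma \ref{transfer} now give $H^q(X,K_X\otimes L\otimes\sI(h))=0$.
\end{proof}

\begin{remark}\label{sharp}
The inequality in Corollary \ref{nef} cannot be weakened for any value of $(\dim V,\nd(L|_V))$. Let $0\leq\nu\leq m\leq n$. Let $B$ be the product of $C^\nu$, where $C$ is a curve of genus at least $2$, with an abelian variety of dimension $m-\nu$. Let $N$ be the pull-back of $K_{C^\nu}$ to $B$. By the K\"unneth formula, $H^q(B,\Omega_B^p\otimes N)\neq0$ whenever $p,q\leq m$ and $p+q\leq2m-\nu$.

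With $A$ ample on $B$, define $\pi:X=\mathbb P(\sO_B\oplus A^{\oplus(n-m)})\to B$, $\xi$ and $Z\cong B$ as in Section 2, and put $L=\xi\otimes\pi^*N$. This line bundle is nef, it is big on every subvariety not contained in $Z$, and $L|_Z=N$. Hence
\[
\max_V\bigl(2\dim V-\nd(L|_V)\bigr)=\max(n,2m-\nu).
\]
The summand $\sO_B$ gives a section $z_0$ of $\xi$ without zeros on $Z$, and $f\mapsto z_0\,\pi^*f$ splits the restriction map
\[
H^q(X,\Omega_X^p\otimes L)\longrightarrow H^q(B,\Omega_B^p\otimes N).
\]
So $H^q(X,\Omega_X^p\otimes L)\neq0$ whenever $\max(p,q)\leq\dim Z$ and $p+q\leq2\dim Z-\nd(L|_Z)$.
\end{remark}

\end{document}
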